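\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newtheorem{rmk}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\ii}{\mathrm i}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Universality of quasi-stationary distributions]{Universality of the quasi-stationary distributions of the Dyson Brownian motion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Dyson Brownian motion with quadratic confinement, at any inverse temperature $\beta>0$, conditioned to stay in a convex domain that is invariant under permutations of the $N$ particles. We prove that its quasi-stationary distribution is locally universal. Around every particle whose label is far from $1$ and $N$, the normalized gaps are close in law to those of the $\mathrm{Sine}_\beta$ process, uniformly over all such domains.

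The proof has two independent parts. The first is a Ky Fan inequality for the Dyson flow. It shows that the principal eigenfunction is log-concave, with or without collisions, and gives an optimal rate of convergence that does not depend on $N$. The second is a universality theorem for every density equal to the $\beta$-th power of the Vandermonde determinant times a symmetric log-concave function. It assumes neither regularity nor product structure, and it also gives bulk universality for all log-concave invariant ensembles of random matrices. For particles conditioned to stay in an interval, we compute the survival rate and the limiting density, whose $R$-transform is the arctangent.
\end{abstract}
\maketitle

\noindent{\it AMS 2020 Subject classifications.} 60B20, 60J60, 60K35, 52A40.

\noindent{\it Key words and Phrases.} Quasi-stationarity, Dyson Brownian motion, log-concavity, universality, $\mathrm{Sine}_\beta$ process.

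\section{Introduction}

\subsection{The model}
Fix $\gamma>0$ and $\omega\ge0$, and put $\beta=2\gamma$. For $N\ge2$, let $\mathscr O=\{x\in\R^N:\ x_1<\dots<x_N\}$. For $x\in\mathscr O$, set
$$b_i(x)=\sum_{j\ne i}\frac1{x_i-x_j},\qquad \mathsf D(x)=\prod_{i<j}(x_j-x_i).$$
The Dyson Brownian motion in the potential $\omega u^2/2$ solves
\begin{equation}\label{eq.L}
dX_t=\gamma\, b(X_t)\,dt-\omega X_t\,dt+dB_t,
\end{equation}
where $B$ is a standard Brownian motion in $\R^N$. Its reversible measure on $\mathscr O$ is
$$m(dx)=\mathsf D(x)^\beta e^{-\omega|x|^2}dx .$$
The particles collide when $\gamma<1/2$, but the equation is well posed for every $\gamma>0$.

\begin{thm}[\cite{CL}]\label{th.CL}
For every starting point in $\overline{\mathscr O}$, equation \eqref{eq.L} has a unique continuous strong solution in $\overline{\mathscr O}$. Almost surely, $X_t\in\mathscr O$ for almost every $t$, and $t\mapsto b(X_t)$ is locally integrable.
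\end{thm}

We kill the process at its first exit time $\sigma_{\mathscr U}$ from a set of the following form.
\begin{quote}
\textbf{(H)} $\mathscr U=\mathscr K\cap\overline{\mathscr O}$, where $\mathscr K\subset\R^N$ is nonempty, open, convex and invariant under permutations of the coordinates. If $\omega=0$, then $\mathscr K$ is bounded.
\end{quote}
For instance, one may require that all the particles stay in an interval, that a convex linear statistic stays below a threshold, or that the diameter $x_N-x_1$ stays below a threshold. Every such set $\mathscr U$ meets the collision set $\partial\mathscr O$.

\subsection{Purpose of this work and motivation}
Guillin, Nectoux and Wu \cite{GNW} proved, in the collision regime, that the process conditioned on survival converges exponentially fast to a quasi-stationary distribution $\rho^*$. Their theorem allows general convex potentials and very general domains. It concerns a fixed $N$, and neither $\rho^*$ nor the rate of convergence is explicit.

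The Dyson Brownian motion is mainly of interest for large $N$, where its equilibrium has the local statistics of random matrices. It is therefore natural to ask whether these statistics survive the conditioning, and how the rate depends on $N$. The conditioning is a strong perturbation: in a fixed interval, the survival probability decays like $e^{-cN^3t}$. Moreover, $\rho^*$ is proportional to $\varphi\,m$, where $\varphi$ is the principal eigenfunction of an $N$-body Dirichlet problem. In general there is no formula for $\varphi$, and $\log\varphi$ is not a sum of few-body terms. The existing universality theorems thus do not apply.

Our main result, Theorem \ref{th.main}, answers both questions under (H), for all $\gamma>0$. The conditioned process converges at rate at least $\omega$, whatever $N$ and $\mathscr K$ are. Under $\rho^*$, the gaps around the $i$-th particle, divided by the mean of the $i$-th gap, converge to those of $\mathrm{Sine}_\beta$ as soon as $\min(i,N-i)\to\infty$. The domain may depend on $N$ in an arbitrary way. The proof combines two results of independent interest.

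First, the Dyson semigroup preserves symmetric log-concave functions, so that $\varphi$ is log-concave (Theorems \ref{th.P} and \ref{th.K}). The reason is that $X_t$ is a convex function of the starting point and of the noise for the majorization order.

Second, log-concavity alone implies universality (Theorem \ref{th.U}). Log-concavity makes the mean repulsion $\E\, b_i$ nondecreasing in $i$. At large scales, this says that the density of particles is superharmonic for the half-Laplacian. We prove a Liouville theorem which forces the density to be locally constant, and then identify the law of the gaps by a coupling.

At the macroscopic scale, $\rho^*$ does depend on the domain. Theorem \ref{th.box} gives its limit shape in an interval. The limiting density is infinite at the absorbing walls.

The confinement is quadratic throughout, and we obtain no rate of convergence towards $\mathrm{Sine}_\beta$.

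\subsection{Notation}
A function on $\R^N$ is \emph{symmetric} if it is invariant under permutations of the coordinates. Functions on $\overline{\mathscr O}$ are identified with their symmetric extensions, and functions on $\mathscr U$ are extended by zero. We write $\mathscr F$ for the set of symmetric log-concave functions $f:\R^N\to[0,\infty)$. This set is stable under products and finite pointwise limits. The non-killed and killed semigroups are
$$P_tf(x)=\E_x[f(X_t)],\qquad P^{\mathscr U}_tf(x)=\E_x[f(X_t)\mathbf 1_{t<\sigma_{\mathscr U}}].$$
The conditioned law is $\nu Q_t^{\mathscr U}=\mathbb P_\nu[X_t\in\cdot\mid t<\sigma_{\mathscr U}]$. A probability measure $\nu$ is \emph{quasi-stationary} if $\nu Q^{\mathscr U}_t=\nu$ for all $t\ge 0$. The $1$-Wasserstein distance is denoted by $W_1$.

\begin{defn}
Let $\mathscr C_N$ be the set of probability measures on $\mathscr O$ of the form $f(x)\,\mathsf D(x)^\beta dx$ with $f\in\mathscr F$. For $\nu\in\mathscr C_N$, let $\mathsf G_{i,k}(\nu)$ be the law under $\nu$ of
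$$\frac{(x_{i+1}-x_i,\ x_{i+2}-x_{i+1},\ \dots,\ x_{i+k}-x_{i+k-1})}{\nu(x_{i+1}-x_i)}.$$
\end{defn}

We write $\mathrm{Sine}_\beta^{(k)}$ for the law of $k$ consecutive gaps under the Palm measure of the $\mathrm{Sine}_\beta$ process of intensity one \cite{VV}. We only use the following description of this law \cite{KS,Na,VV2}. Take the circular $\beta$-ensemble with mean spacing one, choose one of its points uniformly, and record the next $k$ gaps. As the number of points tends to infinity, their law converges to $\mathrm{Sine}_\beta^{(k)}$.

\subsection{Related results}
The closest work on the conditioned process is \cite{GNW}. For $\beta=2$, survival probabilities in the presence of walls can be computed with determinants, see for instance \cite{GLMS}. Dimension-free functional inequalities for the unconditioned equilibrium are in \cite{CLe}.

The deduction of log-concavity of a ground state from Pr\'ekopa's theorem is due to Brascamp and Lieb \cite{BL}. For $\beta=1,2,4$ their argument can be run in a space of matrices. Lemma \ref{le.KF} replaces the matrix model for general $\beta$. A different comparison principle, for the gaps, is used in \cite{Ts}. Implicit schemes for \eqref{eq.L} are studied in \cite{NT}.

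Bulk universality is known for $\beta$-ensembles, that is for $f=\exp(-N\sum_i V(x_i))$ with $V$ fixed and regular \cite{BEY,Sh,BFG}. Universality at a single label was proved in \cite{EY} for $\beta\ge1$, and in \cite{BFG} for $\beta>0$. Smooth pair interactions are treated in \cite{GV}. These works use the explicit form and the smoothness of $f$. In return they express the mean gap through an equilibrium measure, and several of them give rates or allow non-convex potentials. The $\mathrm{Sine}_\beta$ process has also been characterized by a variational principle \cite{EHL}, by loop equations for rational $\beta$ \cite{BH}, and by DLR equations \cite{As,ChL}. We do not use these characterizations. To our knowledge, Theorem \ref{th.U} is new even for $\beta=2$.

Several tools in Section \ref{sec.U} are borrowed. The convexity of the logarithmic interaction was used to prove rigidity in \cite{BEY}. The coupling of two gradient dynamics through their noise comes from \cite{FS} and, for the Dyson Brownian motion, from \cite{BEYY}. The link between a single gap and H\"older regularity was found in \cite{EY}. Here we use the hole-filling method of Widman \cite{Wi} in place of De Giorgi's theory.

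\section{Preliminary results}

\subsection{A Ky Fan inequality}
For $x\in\R^N$ and $0\le k\le N$, let $s_k(x)=\sum_{j>k}x_j$. Write $x\preceq z$ if $s_0(x)=s_0(z)$ and $s_k(x)\le s_k(z)$ for all $k$. On $\overline{\mathscr O}$ this is the majorization order: it means that $x$ is a convex combination of permutations of $z$ \cite{MOA}. Hence
\begin{equation}\label{eq.Schur}
f(x)\ge f(z)\quad\text{for } f\in\mathscr F \text{ and } x,z\in\overline{\mathscr O}\text{ with }x\preceq z.
\end{equation}
For $h>0$ and $y\in\R^N$, the function $\frac12(1+\omega h)|x|^2-x\cdot y-h\gamma\log\mathsf D(x)$ is strictly convex on $\mathscr O$. It tends to $+\infty$ at $\partial\mathscr O$ and at infinity. Its minimizer $x=\mathsf J_h(y)$ is the unique solution in $\mathscr O$ of
\begin{equation}\label{eq.J}
(1+\omega h)x-h\gamma\, b(x)=y.
\end{equation}

\begin{lem}\label{le.KF}
Let $y,y^0,y^1\in\R^N$ and $\theta\in[0,1]$. If $y\preceq(1-\theta)y^0+\theta y^1$, then
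$$\mathsf J_h(y)\preceq(1-\theta)\mathsf J_h(y^0)+\theta\,\mathsf J_h(y^1).$$
\end{lem}

\begin{proof}
Call $x$ and $z$ the left and right sides. Put $e=x-z$ and $D_k=s_k(e)$. Since $\sum_ib_i=0$, we have $D_0=D_N=0$. The function
$$\Pi_k(x):=s_k(b(x))=\sum_{i\le k<j}\frac1{x_j-x_i}$$
is convex on $\mathscr O$. Applying $s_k$ to \eqref{eq.J} therefore gives
$$(1+\omega h)D_k\le h\gamma\big(\Pi_k(x)-\Pi_k(z)\big)=-h\gamma\sum_{i\le k<j}c_{ij}(e_j-e_i),$$
where $c_{ij}^{-1}=(x_j-x_i)(z_j-z_i)$.

Choose $k$ for which $D_k$ is maximal. For fixed $i\le k$, the weights $c_{ij}$ are positive and decrease in $j$, and the partial sums $\sum_{k<j\le l}e_j=D_k-D_l$ are nonnegative. By Abel summation, $\sum_{j>k}c_{ij}e_j\ge0$. Likewise, for fixed $j>k$, the weights increase in $i$ and $\sum_{l<i\le k}e_i=D_l-D_k\le0$, so $\sum_{i\le k}c_{ij}e_i\le0$. It follows that $D_k\le0$.
\end{proof}

Fix $t>0$ and $x\in\overline{\mathscr O}$. For $h=t/n$, define the implicit Euler scheme
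$$X^h_0=x,\qquad X^h_{k+1}=\mathsf J_h\big(X^h_k+B_{(k+1)h}-B_{kh}\big).$$

\begin{lem}\label{le.Eu}
Almost surely, $X^h_n\to X_t$ as $n\to\infty$.
\end{lem}

\begin{proof}
The drift $\mathsf b(x)=\gamma b(x)-\omega x$ satisfies $(x-y)\cdot(\mathsf b(x)-\mathsf b(y))\le0$ on $\mathscr O$. Let $e_k=X^h_k-X_{kh}$ and $e^*=\max_{k\le n}|e_k|$. Then
$$|e_{k+1}|^2-|e_k|^2\le2e_{k+1}\cdot(e_{k+1}-e_k)=2\int_{kh}^{(k+1)h}e_{k+1}\cdot\big(\mathsf b(X^h_{k+1})-\mathsf b(X_s)\big)ds.$$
Write $e_{k+1}=(X^h_{k+1}-X_s)+(X_s-X_{(k+1)h})$. If $\varpi$ is the modulus of continuity of $X$ on $[0,t]$, we obtain
$$(e^*)^2\le2\varpi(h)\Big(h\sum_{k=1}^n|\mathsf b(X^h_k)|+\int_0^t|\mathsf b(X_s)|ds\Big).$$
The integral is finite by Theorem \ref{th.CL}. With $v=(1,2,\dots,N)$, we have $v\cdot b(x)=\sum_{i<j}\frac{j-i}{x_j-x_i}\ge\frac12|b(x)|$. Moreover,
$$\gamma h\sum_{k=1}^n b(X^h_k)=X^h_n-x-B_t+\omega h\sum_{k=1}^nX^h_k.$$
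Hence $(e^*)^2\le C\varpi(h)(1+e^*)$, where $C$ is random, finite and independent of $h$. Thus $e^*\to0$.
\end{proof}

\subsection{On the non-killed semigroup}
For $\omega=0$, the process $X$ is the radial Dunkl process of type $A$ \cite{De}. Its transition density with respect to $m$ is symmetric and equals $c_t\,e^{-(|x|^2+|y|^2)/2t}\mathcal J(x/t,y)$, where the generalized Bessel function satisfies $0<\mathcal J(x,y)\le e^{|x||y|}$ \cite{Ro,RV}. The case $\omega>0$ follows from the usual space-time change of the Ornstein--Uhlenbeck process. In both cases, $P_t$ has a symmetric density $p_t$ with respect to $m$, and
\begin{equation}\label{eq.pt}
p_t(x,x)\le c_t\exp\Big(\frac{2\omega|x|^2}{e^{\omega t}+1}\Big).
\end{equation}

\begin{thm}\label{th.P}
If $f\in\mathscr F$ is bounded, then $P_tf\in\mathscr F$ for all $t>0$.
\end{thm}

\begin{proof}
Outside a Lebesgue-null set, $f$ is a decreasing limit of bounded continuous functions in $\mathscr F$. Since $X_t$ has a density, we may assume that $f$ is continuous.

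Write $X^h_n=\Xi(x,\xi)$, where $\xi\in\R^{nN}$ is the vector of Brownian increments. Let $x,x^0,x^1\in\overline{\mathscr O}$ satisfy $x\preceq(1-\theta)x^0+\theta x^1$, and let $\xi=(1-\theta)\xi^0+\theta\xi^1$. By Lemma \ref{le.KF} and induction,
$$\Xi(x,\xi)\preceq(1-\theta)\Xi(x^0,\xi^0)+\theta\,\Xi(x^1,\xi^1).$$
By \eqref{eq.Schur}, $f(\Xi(x,\xi))\ge f(\Xi(x^0,\xi^0))^{1-\theta}f(\Xi(x^1,\xi^1))^\theta$. The law of $\xi$ is Gaussian, so the Pr\'ekopa--Leindler inequality and Lemma \ref{le.Eu} give
\begin{equation}\label{eq.PL}
P_tf(x)\ge P_tf(x^0)^{1-\theta}\,P_tf(x^1)^\theta .
\end{equation}
Now let $y^0,y^1\in\R^N$. Take for $x^0$, $x^1$ and $x$ the increasing rearrangements of $y^0$, $y^1$ and $(1-\theta)y^0+\theta y^1$. The sum of the $N-k$ largest coordinates is a convex function, so $x\preceq(1-\theta)x^0+\theta x^1$. Then \eqref{eq.PL} is the log-concavity of $P_tf$ on $\R^N$.
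\end{proof}

\section{Results on the killed process}

Assume (H). Then $m(\mathscr U)<\infty$, and $\int_{\mathscr U}p_t(x,x)\,dm<\infty$ by \eqref{eq.pt}. The operator $P^{\mathscr U}_t$ is self-adjoint on $L^2(\mathscr U,m)$ and its kernel is at most $p_t$, so it is Hilbert--Schmidt. It is also positivity improving, because $\mathscr U\cap\mathscr O$ is a connected open set of full measure on which the drift is smooth.

By the Perron--Frobenius theorem, the largest eigenvalue $e^{-\lambda t}$ is simple. Its eigenfunction $\varphi$ is positive almost everywhere, and we normalize it by $m(\varphi^2)=1$. We define it at every point by $\varphi=e^{\lambda}P_1^{\mathscr U}\varphi$. Let $e^{-\lambda't}$ be the next eigenvalue. Since $p_1(x,\cdot)\in L^2(m)$, for $x\in\mathscr U$ and bounded $f$ we have
\begin{equation}\label{eq.sp}
\big|e^{\lambda t}P^{\mathscr U}_tf(x)-\varphi(x)\,m(\varphi f)\big|\le C(x)\,e^{-(\lambda'-\lambda)t}\|f\|_\infty .
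\end{equation}

\begin{thm}\label{th.K}
Assume {\rm(H)}. If $f\in\mathscr F$ is bounded, then $P^{\mathscr U}_tf\in\mathscr F$. Moreover $\varphi\in\mathscr F$, $\varphi>0$ everywhere on $\mathscr K$, and $\lambda'-\lambda\ge\omega$.
\end{thm}

\begin{proof}
\textbf{Step 1.} Log-concavity. Let $(\mathscr K_l)$ be an increasing sequence of compact, convex, permutation-invariant sets whose interiors exhaust $\mathscr K$. By the Markov property and Theorem \ref{th.P}, the function
$$x\mapsto\E_x\Big[f(X_t)\prod_{k=0}^{2^n}\mathbf 1_{\mathscr K_l}(X_{kt2^{-n}})\Big]$$
belongs to $\mathscr F$. Letting $n\to\infty$ and then $l\to\infty$ gives $P^{\mathscr U}_tf\in\mathscr F$. By \eqref{eq.sp} with $f=1$, we get $\varphi\in\mathscr F$. The set $\{\varphi>0\}$ is convex and dense in $\mathscr K$, so it equals $\mathscr K$.

\medskip\noindent
\textbf{Step 2.} The spectral gap. The Dirichlet form $\mathcal E$ of $P^{\mathscr U}_t$ is the closure of $\frac12\int|\nabla g|^2dm$ on the Lipschitz functions with compact support in $\mathscr U$ (see \cite{ASZ} for $P_t$, and \cite[Section 4.4]{FOT} for the killing). By Step 1, $\log\varphi$ is locally Lipschitz on $\mathscr K$. For such a function $g$, we may therefore test the eigenvalue equation against $g^2/\varphi$. This gives
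$$\mathcal E(g,g)-\lambda\, m(g^2)=\frac12\int|\nabla(g/\varphi)|^2\varphi^2dm\ \ge\ \omega\big(m(g^2)-m(g\varphi)^2\big).$$
The last step is the Brascamp--Lieb inequality \cite{BL} for $\varphi^2m$, whose density is $e^{-\omega|x|^2}$ times a log-concave function. The bound extends to the domain of $\mathcal E$, and we apply it to the second eigenfunction.
\end{proof}

\section{Universality for log-concave gases}\label{sec.U}

This section does not use the previous ones. Its goal is the following theorem.

\begin{thm}\label{th.U}
Let $\beta>0$, $k\ge1$ and $\delta>0$. There is $n=n(\beta,k,\delta)$ such that, for all $N$, all $\nu\in\mathscr C_N$ and all labels $i$ with $n<i\le N-n$,
$$W_1\big(\mathsf G_{i,k}(\nu),\ \mathrm{Sine}^{(k)}_\beta\big)\le\delta.$$
\end{thm}

A log-concave function of a matrix remains log-concave on diagonal matrices. Weyl's integration formula thus gives the next statement.

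\begin{cor}
Consider a real symmetric, complex Hermitian or quaternionic Hermitian random matrix whose density is log-concave and invariant under orthogonal, unitary or symplectic conjugation. Its ordered eigenvalues satisfy the conclusion of Theorem \ref{th.U}, with $\beta=1$, $2$ or $4$ respectively. In particular, this holds for the uniform law on any invariant convex body.
\end{cor}

\begin{rmk}
Convexity is the exact threshold in the family $f=\exp(-\sum_i|x_i|^\alpha)$. For $\beta=2$, the local limit at the origin is the sine process if and only if $\alpha\ge1$ \cite{CKM}.
\end{rmk}

In this section, $c,C>0$ and the constants implied by $O(\cdot)$ and $\asymp$ depend only on $\beta$, unless otherwise indicated. The $L^p$ norm of a random variable is written $\|\cdot\|_p$.

\subsection{Mean positions and mean forces}
Call $\nu\in\mathscr C_N$ \emph{regular} if $f=e^{-U}$, where $U$ is smooth on $\R^N$ and $\nabla^2U$ is bounded and uniformly positive definite.

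\begin{lem}\label{le.red}
Let $\nu\in\mathscr C_N$. The law of $N'$ consecutive particles belongs to $\mathscr C_{N'}$. Moreover, $\nu$ is a limit of regular measures, in total variation and with convergence of all moments.
\end{lem}

\begin{proof}
Let $J$ be the interval of labels that we keep. Remove from the density the factor $\prod_{i<j,\ i,j\in J}(x_j-x_i)^\beta$, and drop the ordering constraints inside $J$. What remains is log-concave on $\R^N$ and symmetric in $(x_i)_{i\in J}$. By Pr\'ekopa's theorem, both properties persist after the other variables are integrated out.

For the second claim, write $f=e^{-U}$. The sublevel sets of $U$ are convex and have finite measure for $|\mathsf D|^\beta dx$. Those with nonempty interior are therefore bounded, and $U$ grows at least linearly. Replace $U$ by $\inf_y\{U(y)+l|x-y|^2\}$, mollify with a radial kernel, and add $|x|^2/l$. As $l\to\infty$, dominated convergence applies.
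\end{proof}

From now on, $\nu\in\mathscr C_{2n+1}$ is regular and the particles are labelled by $-n,\dots,n$. Define
$$a_j=\E[x_j-x_0],\qquad F_j=\E[b_j(x)],\qquad \E\Big[\frac1{x_i-x_j}\Big]=\frac{1+\varepsilon_{ij}}{a_i-a_j}\quad(i\ne j).$$
The density of $\nu$, extended by zero, belongs to $W^{1,1}(\R^{2n+1})$. Integration by parts gives $\beta F_j=\E[\partial_jU]$. Since $U$ is symmetric and convex,
\begin{equation}\label{eq.mono}
\partial_iU\le\partial_jU\ \text{ on }\mathscr O,\quad\text{and hence}\quad F_i\le F_j,\qquad\text{for } i<j.
\end{equation}

\begin{lem}\label{le.mom}
Let $i<j$, $\xi=(x_j-x_i)/(a_j-a_i)$ and $k_0=16/\beta$. Then
$$0\le\varepsilon_{ij}\le\frac2{\beta(j-i+1)},\qquad\|\xi\|_p\le C_p\ \ (p\ge1),\qquad\|\xi^{-1}\|_{1+\beta/2}\le C,$$
and $\|\xi^{-1}\|_8\le C$ if $j-i\ge k_0$. If a vector $v$ is supported in $\{i,\dots,j\}$ and $\sum_lv_l=0$, then
\begin{equation}\label{eq.BL}
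\operatorname{Var}(v\cdot x)\le C|v|^2\,\frac{(a_j-a_i)^2}{j-i+1}.
\end{equation}
\end{lem}

\begin{proof}
Let $H=U-\beta\log\mathsf D$ and $J=\{i,\dots,j\}$. For a vector $e$ with mean $\bar e$ on $J$,
\begin{equation}\label{eq.Hess}
\nabla^2H(e,e)\ge\frac{\beta}{(x_j-x_i)^2}\sum_{i\le p<q\le j}(e_p-e_q)^2=\frac{\beta|J|}{(x_j-x_i)^2}\sum_{p\in J}(e_p-\bar e)^2 .
\end{equation}
The right side is at least $\kappa(e_j-e_i)^2/(x_j-x_i)^2$, with $\kappa=\beta|J|/2\ge\beta$. Thus $e^{-H}(x_j-x_i)^{-\kappa}$ is log-concave. By Pr\'ekopa's theorem, the density $\mathsf f$ of $\xi$ is $t^\kappa$ times a log-concave function.

Let $\mathsf g$ be the Gamma density with shape $\kappa+1$ and mean one. Then $\mathsf f/\mathsf g$ is log-concave, so $\{\mathsf f\ge\mathsf g\}$ is an interval. The two densities have the same mean. Hence either they coincide, or this interval has endpoints $0<t_1<t_2<\infty$. Given a convex function $\phi$, subtract the affine function that agrees with it at $t_1$ and $t_2$. This shows that $\int\phi\,\mathsf f\le\int\phi\,\mathsf g$.

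The moment bounds follow, since $\mathsf g$ has negative moments of all orders below $\kappa+1$ and $\int t^{-1}\mathsf g=1+1/\kappa$. Jensen's inequality gives $\varepsilon_{ij}\ge0$. Finally, \eqref{eq.BL} follows from \eqref{eq.Hess} and the Brascamp--Lieb inequality $\operatorname{Var}(v\cdot x)\le\E[v\cdot(\nabla^2H)^{-1}v]$.
\end{proof}

Set $\varepsilon_{jj}=-1$, so that $|\varepsilon_{jl}|\le C/(1+|j-l|)$ for all $j,l$. Define
$$S(z)=\sum_j\frac1{z-a_j},\qquad R(z)=\sum_{j,l}\frac{\varepsilon_{jl}}{(z-a_j)(z-a_l)}.$$
Let $R^*(z)$ be the sum of the absolute values of the terms of $R(z)$.

\begin{lem}\label{le.ap}
Let $|i|\le n/100$ and $1\le K\le n/100$. Put $L=a_{i+K}-a_{i-K}$ and $z=a_i+\ii L$. Then
\begin{gather}
a_{i+K}-a_i\asymp a_i-a_{i-K},\label{eq.D}\\
T(K'):=\sum_{|l-i|>K'}\frac1{(a_l-a_i)^2}\le C\Big(\frac K{K'}\Big)^c\frac K{L^2}\qquad\text{for all }K'\ge K,\label{eq.T}\\
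R^*(z)\le C\,\frac{K\log(2K)}{L^2},\label{eq.R}\\
c\,\frac KL\le|\Im S(z)|\le|S(z)-F_j|\le C\,\frac KL\qquad\text{for }|j-i|\le K.\label{eq.F}
\end{gather}
\end{lem}

\begin{proof}
We shift the labels and the origin so that $i=0$ and $a_0=0$.

\medskip\noindent
\textbf{Step 1.} A virial inequality. Let $J$ be an interval of labels, and let $\bar a$ be the mean of $(a_p)_{p\in J}$. By \eqref{eq.mono}, $\sum_{p\in J}(a_p-\bar a)F_p\ge0$. The pairs inside $J$ contribute $\sum_{p<q}(1+\varepsilon_{pq})\le C|J|^2$ to this sum. A label $l\notin J$ contributes
$$\E\sum_{p\in J}\frac{a_p-\bar a}{x_p-x_l}=-\frac1{|J|}\sum_{\substack{p,q\in J\\p<q}}(a_q-a_p)\,\E\frac{x_q-x_p}{|x_l-x_p|\,|x_l-x_q|}.$$
By Lemma \ref{le.mom}, every normalized difference $\xi$ satisfies $-C\le\E\log\xi\le0$. Jensen's inequality for the exponential bounds the last expectation from below, and we get
\begin{equation}\label{eq.V}
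\sum_{l\notin J}\ \sum_{\substack{p,q\in J\\p<q}}\frac{(a_q-a_p)^2}{|a_l-a_p|\,|a_l-a_q|}\le C|J|^3 .
\end{equation}

\noindent
\textbf{Step 2.} Proof of \eqref{eq.D} and \eqref{eq.T}. In this step we allow any $K\le n/8$. Take $J=[-\lfloor K/2\rfloor,2K]$ in \eqref{eq.V}, and keep only the terms with
$$-K\le l<-\lfloor K/2\rfloor\le p\le0,\qquad K\le q\le2K.$$
There are at least $K^3/4$ of them, and each is at least $a_K^2/\big(|a_{-K}|(a_K+|a_{-K}|)\big)$. Hence $a_K\le C|a_{-K}|$. The reverse bound follows by reflection. Thus any two adjacent blocks of $K$ gaps have comparable mean lengths, provided that there are $2K$ labels on each side of their common endpoint. This proves \eqref{eq.D}.

Next take $J=[-K,K]$, and keep the terms with $p\le-K/2$ and $q\ge K/2$. For these terms, $a_q-a_p\ge cL$, while $|a_l-a_p|$ and $|a_l-a_q|$ are at most $C|a_l|$. Therefore $T(K)\le CK/L^2$. Applied at $2K$, this bound gives
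$$T(2K)\le\frac{CK}{(a_{2K}-a_{-2K})^2}\le C\big(T(K)-T(2K)\big),$$
so $T(2K)\le(1-c)T(K)$. Iteration proves \eqref{eq.T} for $K'\le n/8$. The other values of $K'$ follow because $T$ is nonincreasing and vanishes for $K'\ge 2n$.

\medskip\noindent
\textbf{Step 3.} Proof of \eqref{eq.R}. For nonnegative sequences $u$ and $v$,
\begin{equation}\label{eq.Hi}
\sum_{j,l}\frac{u_jv_l}{1+|j-l|}\le C\Big(\sum_ju_j^2\log(2+|j|)\Big)^{1/2}\Big(\sum_lv_l^2\log(2+|l|)\Big)^{1/2}.
\end{equation}
To see this, use the Cauchy--Schwarz inequality when $2|j-l|\le\max(|j|,|l|)$. For the other pairs the kernel is at most $C/(1+|j|+|l|)$, and Hilbert's inequality applies. We take $u_j=v_j=|z-a_j|^{-1}$, bound it by $1/L$ for $|j|\le K$, and use \eqref{eq.T} on dyadic blocks for $|j|>K$. This gives \eqref{eq.R}.

\medskip\noindent
\textbf{Step 4.} Proof of \eqref{eq.F}. The lower bound comes from the labels $|j|\le K$. For the upper bound, let $h_j$ be the distance from $a_j$ to $\R\setminus(a_K,a_{4K})$, divided by $L$. By Step 2, $\sum_jh_j\asymp K$. In the sum $\sum_jh_jF_j$, the pairs inside $[-8K,8K]$ contribute
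$$\sum_{p<q}(1+\varepsilon_{pq})\frac{h_p-h_q}{a_p-a_q}=O(K^2/L).$$
For $K\le j\le4K$ and $|l|>8K$, we have $|a_l-a_j|\ge c|a_l|$, and thus
$$\frac{1+\varepsilon_{jl}}{a_j-a_l}=\frac1{z-a_l}+O\Big(\frac L{a_l^2}+\frac1{|j-l|\,|a_l|}\Big).$$
By \eqref{eq.T} and the Cauchy--Schwarz inequality, the sum of these terms over $|l|>8K$ is $S(z)+O(K/L)$. So a weighted average of the $F_j$ with $j\ge K$ equals $S(z)+O(K/L)$. By reflection, the same holds for a weighted average of the $F_j$ with $j\le-K$. By \eqref{eq.mono}, every $F_j$ with $|j|\le K$ lies between these two averages.
\end{proof}

\subsection{A Liouville theorem}

\begin{prop}\label{pr.rig}
Let $\nu_n\in\mathscr C_{2n+1}$ be regular measures with $a_1=1$, where $n\to\infty$. After passing to a subsequence and dilating all the $\nu_n$ by one constant $r>0$, the following hold.
\begin{enumerate}
\item[\rm\textbf{i}.] For every $j$, $F_j-F_0\to0$.
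\item[\rm\textbf{ii}.] The sequence $(x_j-x_0)_j$ converges in law to a strictly increasing sequence $(x_j)_{j\in\mathbb Z}$. For $i<j$ and $p\ge1$, this limit satisfies
\begin{equation}\label{eq.rig}
\|x_j-x_i-(j-i)\|_p\le C_p\log^2(2+j-i),\qquad\Big\|\frac{j-i}{x_j-x_i}\Big\|_s\le C.
\end{equation}
Here $s=1+\beta/2$, and one may also take $s=8$ when $j-i\ge k_0$.
\end{enumerate}
\end{prop}

\begin{proof}
\textbf{Step 1.} The limiting equation. Put
$$f_j=F_j-F_0,\qquad \Phi=S-F_0,\qquad \mu_j=2f_j/a_j\quad(j\ne0).$$
By \eqref{eq.mono}, $\mu_j\ge0$. Symmetrizing the double sum gives
$$2\sum_j\frac{F_j}{z-a_j}=\sum_{j\ne l}\frac{1+\varepsilon_{jl}}{(z-a_j)(z-a_l)}=S(z)^2+R(z).$$
With the real number $A=F_0^2-\sum_{j\neq0}\mu_j$, this identity reads
\begin{equation}\label{eq.loop}
\Phi(z)^2+R(z)=A+zM(z),\qquad M(z)=\sum_{j\ne0}\frac{\mu_j}{z-a_j}.
\end{equation}

By Lemmas \ref{le.mom} and \ref{le.ap}, we may assume that all the $a_j$, $f_j$ and $\varepsilon_{jl}$ converge, as does the law of $(x_j-x_0)_j$. By \eqref{eq.D}, the limits $a_j$ are strictly increasing and tend to $\pm\infty$ as $j\to\pm\infty$. By \eqref{eq.T} and \eqref{eq.Hi}, $\Phi'$ and $R$ converge locally uniformly outside the points $a_j$. By \eqref{eq.F}, so does $\Phi$ along a further subsequence. The number $A$ is the mean of $\Phi^2+R$ on a small circle around $0$, so $A$ and $M$ converge too.

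From now on all these symbols denote the limits. The identity $\Phi^2+R=A+zM$ still holds, and Lemma \ref{le.ap} holds for all $i$ and $K$, with $S-F_j$ read as $\Phi-f_j$. The function $M$ is meromorphic and real on $\R$, with residue $\mu_j$ at $a_j$. By Fatou's lemma,
\begin{equation}\label{eq.ImM}
-\Im M(z)\ge\sum_{j\neq 0}\frac{\mu_j\Im z}{|z-a_j|^2}\ge0\qquad\text{for }\Im z>0.
\end{equation}

\noindent
\textbf{Step 2.} Let $L_K=a_K-a_{-K}$. We claim that $K/L_K$ is bounded.

Suppose that $K/L_K\to\infty$ along a subsequence. The functions $\Phi_K(w)=\frac{L_K}K\Phi(L_Kw)$ map the upper half-plane into the lower one. By \eqref{eq.F}, $c\le|\Im\Phi_K(\ii)|\le|\Phi_K(\ii)|\le C$. A subsequence thus converges locally uniformly to a function $\Phi_\infty$ with $\Im\Phi_\infty<0$. The measure in the Nevanlinna representation of $-\Phi_\infty$ is the vague limit of $\frac1K\sum_j\delta_{a_j/L_K}$. By \eqref{eq.D}, $|a_j|\asymp L_K$ for $K\le|j|\le2K$. Hence this measure charges both $(-\infty,0)$ and $(0,\infty)$.

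Multiply \eqref{eq.loop} by $L_K^2/K^2$ and evaluate it at $z=L_Kw$. The term containing $A$ tends to zero by assumption. The term containing $R$ tends to zero by \eqref{eq.R}, since $R^*(L_Kw)\le C_wR^*(\ii L_K)$. By \eqref{eq.ImM}, we obtain
$$\Im\big(\Phi_\infty(w)^2/w\big)\le0\qquad\text{for }\Im w>0.$$
Let $\vartheta=\arg\Phi_\infty\in(-\pi,0)$. The continuous function $2\vartheta-\arg w$ takes its values in $(-3\pi,0)$ and avoids $(-2\pi,-\pi)$. By connectedness, one of the two inequalities
$$\vartheta(w)\ge\tfrac12(\arg w-\pi),\qquad\vartheta(w)\le-\pi+\tfrac12\arg w$$
holds in the whole half-plane.

In the first case, $\vartheta$ tends to $0$ on $(-\infty,0)$. By Schwarz reflection, $\log\Phi_\infty$ extends analytically across this half-line, with real values on it. The measure then does not charge $(-\infty,0)$. In the second case, $\vartheta$ tends to $-\pi$ on $(0,\infty)$, and the measure does not charge $(0,\infty)$. Both cases are impossible, which proves the claim.

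\medskip\noindent
\textbf{Step 3.} Proof of Item \textbf i. By Step 2, \eqref{eq.R} and \eqref{eq.F}, the left side of \eqref{eq.loop} is bounded at the points $\ii L_K$. So $L_KM(\ii L_K)$ is bounded, and \eqref{eq.ImM} gives $\sum_j\mu_j<\infty$.

On the other hand, \eqref{eq.F} gives $|f_j|\le C|j|/|a_j|$. Therefore
$$\mu_j=\frac{2|f_j|}{|a_j|}\ge c\,\frac{f_j^2}{|j|}.$$
On each side of the origin, $|f_j|$ is nondecreasing in $|j|$. Since the harmonic series diverges, all the $f_j$ vanish.

\medskip\noindent
\textbf{Step 4.} The mean positions. The function $M$ is now entire, real on $\R$, and satisfies $\Im M\le0$ in the upper half-plane. It is thus affine, and it vanishes because $L_KM(\ii L_K)$ is bounded. Hence $\Phi^2-A=-R$.

By \eqref{eq.R} and \eqref{eq.F}, there is $K_0=K_0(\beta)$ such that
$$|\Phi^2-A|\le\tfrac12(\Im\Phi)^2\quad\text{at all the points }a_i+\ii(a_{i+K_0}-a_{i-K_0}).$$
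If $A\ge0$, the left side is at least $(\Im\Phi)^2>0$, which is impossible. So $A=-\pi^2r^2$ for some $r>0$. After dilating by $r$, we have $A=-\pi^2$. Since $\Im\Phi<0$, we have $|\Phi-\ii\pi|\ge\max(\pi,|\Im\Phi|)$. At the points above, it follows that $|\Phi+\ii\pi|\le\frac12|\Im\Phi|$, and thus $|\Im\Phi|\asymp1$. By \eqref{eq.F} and \eqref{eq.D},
\begin{equation}\label{eq.gap}
a_{i+1}-a_i\asymp1\quad\text{uniformly in }i.
\end{equation}
Then \eqref{eq.R} gives, for all $t\in\R$ and $\eta\ge1$,
$$|\Phi(t+\ii\eta)+\ii\pi|\le\frac{R^*(t+\ii\eta)}\pi\le C\,\frac{\log(2\eta)}\eta .$$

For $i<j$, integrate $\Phi$ around the rectangle of half-height $j-i$ whose vertical sides pass through the midpoints of $[a_i,a_{i+1}]$ and $[a_j,a_{j+1}]$. It encloses $j-i$ poles of residue one. On the parts of the vertical sides with $|\eta|\le1$, the derivative $\Phi'=-\sum_l(z-a_l)^{-2}$ is bounded, and hence so is $\Phi$. We obtain
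\begin{equation}\label{eq.mean}
a_j-a_i=j-i+O\big(\log^2(2+j-i)\big).
\end{equation}

\noindent
\textbf{Step 5.} The fluctuations. Fix $i<j$ and return to $\nu_n$, with $n$ large. Let $J'\subset J\subset[i,j]$ be intervals of labels with $|J|\le2|J'|$. By \eqref{eq.BL} and \eqref{eq.gap}, the difference between the averages of $x$ over $J'$ and over $J$ has variance at most $C$. One can go from $\{i\}$ to $[i,j]$, and then to $\{j\}$, in $O(\log(2+j-i))$ such steps. Thus $\operatorname{Var}(x_j-x_i)\le C\log^2(2+j-i)$.

The variable $x_j-x_i$ is log-concave, so its centered $L^p$ norms are at most $C_p$ times its standard deviation. With \eqref{eq.mean}, this proves the first bound in \eqref{eq.rig}. The second follows from Lemma \ref{le.mom} and \eqref{eq.gap}.
\end{proof}

\subsection{Coupling}

\begin{lem}\label{le.cpl}
Let $e^{-H}$ and $e^{-H'}$ be log-concave probability densities in $W^{1,1}(\R^N)$. They admit a coupling $(x,x')$ such that
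$$\E\big[\nabla\phi(x-x')\cdot\big(\nabla H(x)-\nabla H'(x')\big)\big]=0$$
for every bounded $C^1$ function $\phi$ with bounded gradient.
\end{lem}

\begin{proof}
Let $e^{-H_l}$ and $e^{-H'_l}$ be the convolutions of the two densities with the Gaussian kernel of variance $1/l$. The Hessians of $H_l$ and $H_l'$ lie between $0$ and $l$. Consider stationary solutions of
$$dZ=dB-\tfrac12\nabla H_l(Z)\,dt,\qquad dZ'=dB-\tfrac12\nabla H'_l(Z')\,dt,$$
driven by the same Brownian motion. Let $\mathbb Q_l$ be the law of $(Z_t,Z_t')$ averaged over $t\in[0,l]$. Differentiating $\phi(Z_t-Z'_t)$ in time shows that, for $\mathbb Q_l$, $H_l$ and $H_l'$, the expectation in the statement is at most $4\|\phi\|_\infty/l$ in absolute value.

Any weak limit point of $(\mathbb Q_l)$ is then a suitable coupling. Indeed, $e^{-H_l}\to e^{-H}$ in $W^{1,1}$. Hence, for a continuous compactly supported vector field $g$,
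$$\int|\nabla H_l-g|\,e^{-H_l}\to\int|\nabla H-g|\,e^{-H}.$$
The limit can be made arbitrarily small, and the same is true for $H'$. This allows us to pass to the limit.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th.U}]
Suppose that the theorem fails. By Lemma \ref{le.red} and a dilation, there are regular measures $\nu_n\in\mathscr C_{2n+1}$, with $n\to\infty$ and $a_1=1$, for which the law of the $k$ gaps following $x_0$ stays at $W_1$ distance at least $\delta/2$ from $\mathrm{Sine}^{(k)}_\beta$.

\medskip\noindent
\textbf{Step 1.} A reference sequence. Seen from one of its points, the circular $\beta$-ensemble with $2n+2$ points has density proportional to
$$\mathsf D(x)^\beta\prod_{i<j}\Big(\frac{\sin((x_j-x_i)/2)}{x_j-x_i}\Big)^\beta\prod_i\sin^\beta(x_i/2),\qquad0<x_{-n}<\dots<x_n<2\pi.$$
The function $\sin(t/2)/t$ is even and log-concave on $(-2\pi,2\pi)$, so this law belongs to $\mathscr C_{2n+1}$. The law of its gaps is invariant under cyclic shifts. After a dilation and Lemma \ref{le.red}, we get regular measures $\nu_n'$ with $a_1=1$, for which the law of the $k$ gaps following $x_0$ converges to $\mathrm{Sine}_\beta^{(k)}$.

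Apply Proposition \ref{pr.rig} to both sequences, along a common subsequence. Then couple the dilated measures by Lemma \ref{le.cpl}. Let $(x,x')$ be a limit in law of the pair of configurations, each seen from its particle of label $0$. Both $x$ and $x'$ satisfy \eqref{eq.rig}.

It is enough to show that $x=x'$. Indeed, the two dilation factors are then equal, since they are the means of $x_1$ and $x_1'$. So the gaps of $\nu_n$ converge in law to $\mathrm{Sine}_\beta^{(k)}$. Their second moments are bounded, so they also converge in $W_1$, which is a contradiction.

\medskip\noindent
\textbf{Step 2.} An energy identity. Put $d=x-x'$ and
$$c_{ij}=\frac1{(x_i-x_j)(x'_i-x'_j)}>0,\qquad\text{so that}\qquad\frac1{x_i-x_j}-\frac1{x'_i-x'_j}=-c_{ij}(d_i-d_j).$$
For $K=2^q$, define
$$\zeta_i=\min\big(1,(2-|i|/K)_+\big),\qquad e_i=d_i-\frac{\sum_j\zeta_j^2d_j}{\sum_j\zeta_j^2},\qquad h_i=\zeta_i^2e_i.$$
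Note that $\sum_ih_i=0$. By \eqref{eq.rig} and H\"older's inequality,
\begin{equation}\label{eq.ec}
\|e_i\|_p\le C_p\log^2(2K+|i|),\qquad\|(i-j)^2c_{ij}-1\|_2\le C|i-j|^{-1/2}\ \text{ if }|i-j|\ge k_0.
\end{equation}
We claim that
\begin{equation}\label{eq.id}
\sum_{i<j}\E[t_{ij}]=0,\qquad\text{where } t_{ij}=c_{ij}(e_i-e_j)(\zeta_i^2e_i-\zeta_j^2e_j).
\end{equation}
The series converges absolutely in $L^1$. Indeed, each term is integrable by \eqref{eq.rig}, it vanishes unless one label is in $[-2K,2K]$, and \eqref{eq.ec} controls the sum over the other label.

At finite $n$, apply Lemma \ref{le.cpl} to $\phi(d)=\Theta(\sum_i\zeta_i^2e_i^2)$, where $\Theta$ is smooth and $\Theta'$ has compact support. The gradient $\nabla\phi=2\Theta'h$ is bounded, is supported on the labels $|i|\le2K$, and has zero sum. By \eqref{eq.mono} and Item \textbf i of Proposition \ref{pr.rig},
$$\E|\nabla\phi\cdot\nabla U(x)|\le C_{K,\Theta}\,\E[\partial_{2K}U-\partial_{-2K}U]=C_{K,\Theta}\,\beta\,(F_{2K}-F_{-2K})\to0.$$
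For a label $l$ with $|l|\ge4K+k_0$, Lemma \ref{le.mom} and \eqref{eq.D} give
$$\E\Big|\sum_i\frac{\partial_i\phi}{x_i-x_l}\Big|\le C_{K,\Theta}\,\E\frac{x_{2K}-x_{-2K}}{(x_l-x_{2K})(x_l-x_{-2K})}\le\frac{C_{K,\Theta}}{a_l^2}.$$
By \eqref{eq.T}, the tails of the sum over $l$ are small, uniformly in $n$. The same two bounds hold for $x'$. The finitely many remaining terms are uniformly integrable, by Lemma \ref{le.mom}. Letting $n\to\infty$ gives $\E[\Theta'\sum_{i<j}t_{ij}]=0$. Letting $\Theta'$ increase to $1$ proves \eqref{eq.id}.

\medskip\noindent
\textbf{Step 3.} A Caccioppoli inequality. Set
$$\mathscr E_q=\sum_{-K\le i<j\le K}\E\big[c_{ij}(d_i-d_j)^2\big].$$
These are the terms of \eqref{eq.id} with both labels in $[-K,K]$. Hence $\mathscr E_q\le\sum_{i<j}\E[t_{ij}^-]$, where $t^-$ is the negative part. We use the two identities
\begin{align*}
t_{ij}&=c_{ij}(\zeta_ie_i-\zeta_je_j)^2-c_{ij}(\zeta_i-\zeta_j)^2e_ie_j,\\
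t_{ij}&=c_{ij}\zeta_i^2(e_i-e_j)^2+c_{ij}(d_i-d_j)(\zeta_i^2-\zeta_j^2)e_j .
\end{align*}
Let $\sigma=\min(1,\beta/4)$ and
$$w_{ij}=|\zeta_i-\zeta_j|\,(|e_i|+|e_j|)\Big(\frac1{|x_i-x_j|}+\frac1{|x'_i-x'_j|}\Big).$$
The identities show that $t^-_{ij}\le\min(w_{ij}^2,2w_{ij})\le2w_{ij}^{1+\sigma}$.

Consider first the pairs with $|i-j|\le k_0+K^{\sigma/2}$. At most $CK^{1+\sigma/2}$ of them have $\zeta_i\ne\zeta_j$. For each of these, $\|w_{ij}\|_{1+\sigma}\le CK^{-1}\log^2(2K)$ by \eqref{eq.rig} and \eqref{eq.ec}. Their total contribution is thus at most $CK^{-c}$.

For the other pairs, the first identity and \eqref{eq.ec} give
$$\E[t^-_{ij}]\le\frac{(\zeta_i-\zeta_j)^2}{(i-j)^2}\Big(\E[e_i^2+e_j^2]+CK^{-\sigma/4}\log^4(2K+|i|+|j|)\Big).$$
Since $\sum_{j\neq i}(\zeta_i-\zeta_j)^2(i-j)^{-2}\le CK(K+|i|)^{-2}$, we conclude that
\begin{equation}\label{eq.Cac}
\mathscr E_q\le C\sum_i\frac{K\,\E[e_i^2]}{(K+|i|)^2}+CK^{-c}.
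\end{equation}
In particular, $\mathscr E_q\le C(1+q)^4$.

\medskip\noindent
\textbf{Step 4.} Hole filling. Let $D_0=\mathscr E_0$ and $D_l=\mathscr E_l-\mathscr E_{l-1}\ge0$. Let $V_l$ be the average of $\E[(d_i-d_j)^2]$ over $|i|,|j|\le2^l$. Compare both $d_i$ and $d_j$ with $d_p$, and average over $2^{l+1}<p\le2^{l+2}$. The pairs $(i,p)$ are counted in $D_{l+2}$ and satisfy $|i-p|\asymp2^l$. So \eqref{eq.rig} and \eqref{eq.ec} give
$$V_l\le CD_{l+2}+C2^{-cl}.$$
The averages of $d$ over $[-2^{l-1},2^{l-1}]$ and $[-2^l,2^l]$ differ by at most $CV_l^{1/2}$ in $L^2$. Likewise, the weighted average in the definition of $e_i$ is within $CV_{q+1}^{1/2}$ of the average over $[-2K,2K]$. Hence, for $p>q$,
$$2^{-p}\sum_{|i|\le2^p}\E[e_i^2]\le C(p-q)\sum_{q<l\le p}V_l.$$
The sum in \eqref{eq.Cac} is at most $C$ times the sum of these quantities over $p>q$, with weights $2^{q-p}$. We obtain
$$\sum_{l\le q}D_l\le C\sum_{l>q}2^{(q-l)/2}D_l+C2^{-cq}.$$

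For $3/4\le\theta<1$, the sum $\Sigma(\theta)=\sum_l\theta^lD_l$ is finite by Step 3. Multiply the last inequality by $\theta^q$ and sum over $q\ge0$. This gives
$$\frac{\Sigma(\theta)}{1-\theta}\le C\,\Sigma(\theta)+C,$$
with $C$ independent of $\theta$. Thus $\Sigma(\theta)\to0$ as $\theta\to1$. Since $\Sigma$ is nondecreasing, all the $D_l$ vanish. Therefore $d$ is almost surely constant, and $d_0=0$ gives $x=x'$.
\end{proof}

\section{Main result and extension}

\subsection{Main result}

\begin{thm}\label{th.main}
Let $\gamma>0$ and $\omega\ge0$, and assume {\rm(H)}. Then $\rho^*=\varphi\,m/m(\varphi)$ is a quasi-stationary distribution, and the following hold.
\begin{enumerate}
\item[\rm\textbf A.] The function $\varphi$ is log-concave, and $\rho^*\in\mathscr C_N$.
\item[\rm\textbf B.] For every $x\in\mathscr U$, there is a constant $C$, depending on $x$ and on the model, such that for all $t\ge0$,
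$$\sup_{\mathcal A}\big|\delta_xQ^{\mathscr U}_t(\mathcal A)-\rho^*(\mathcal A)\big|\le Ce^{-(\lambda'-\lambda)t},\qquad\text{and}\qquad\lambda'-\lambda\ge\omega .$$
\item[\rm\textbf C.] For all $k\ge1$ and $\delta>0$, there is an integer $n$, depending only on $\gamma$, $k$ and $\delta$, such that
$$W_1\big(\mathsf G_{i,k}(\rho^*),\ \mathrm{Sine}^{(k)}_{2\gamma}\big)\le\delta\qquad\text{whenever }n<i\le N-n.$$
\item[\rm\textbf D.] Item {\rm\textbf C} holds, with the same $n$, for the measure $\varphi^2m$. It also holds for $\nu Q^{\mathscr U}_t$ at every time $t\ge0$, if $\nu=f\mathbf 1_{\mathscr U}\,m$ is a probability measure with $f\in\mathscr F$ bounded.
\end{enumerate}
\end{thm}

\begin{proof}
By symmetry of $P^{\mathscr U}_t$, the measure $(f\mathbf 1_{\mathscr U}\,m)Q^{\mathscr U}_t$ is proportional to $(P^{\mathscr U}_tf)\,m$. Taking $f$ proportional to $\varphi$ shows that $\rho^*$ is quasi-stationary. Items \textbf A and \textbf B follow from Theorem \ref{th.K} and \eqref{eq.sp}. By Theorem \ref{th.K}, all the measures in Items \textbf C and \textbf D belong to $\mathscr C_N$, so Theorem \ref{th.U} applies to them.
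\end{proof}

By Item \textbf B, $\rho^*$ is the quasi-stationary distribution of \cite{GNW} whenever both results apply. The measure $\varphi^2m$ is the equilibrium of the process conditioned to survive forever.

\begin{rmk}
The bound $\lambda'-\lambda\ge\omega$ is optimal. If $\omega>0$ and $\mathscr K$ is invariant under translations along $(1,\dots,1)$, the center of mass is an Ornstein--Uhlenbeck process independent of the killing. Then $\lambda'-\lambda=\omega$.

In Item \textbf C, convexity of $\mathscr U$ alone would not be enough. The convex constraint $2(x_{i+1}-x_i)<x_{i+2}-x_{i+1}$ is incompatible with the conclusion, since all the gaps of $\mathrm{Sine}_\beta$ have the same mean.
\end{rmk}

\subsection{Extension: the limit shape in an interval}
Let $I=(-\pi/2,\pi/2)$ and $\mathscr K=I^N$. Other centered intervals reduce to this one by scaling. The parameters $\gamma>0$ and $\omega\ge0$ are fixed, and the constants may now depend on both.

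\begin{thm}\label{th.box}
As $N\to\infty$,
$$\lambda=\frac{\gamma^2}6N^3+O(N^{8/3}).$$
There is a probability measure $\varrho$ on $I$ whose Cauchy transform $G(z)=\int\frac{\varrho(dy)}{z-y}$ satisfies
$$z=\frac1{G(z)}+\arctan G(z),\qquad\Im z>0.$$
For every weak neighborhood $\mathcal N$ of $\varrho$, there is $c>0$ such that, for large $N$,
$$\rho^*\Big[\frac1N\sum_i\delta_{x_i}\notin\mathcal N\Big]\le e^{-cN^2}.$$
The density of $\varrho$ is positive and analytic on $I$. At distance $d\to0$ from a wall, it is equivalent to $\frac{\sqrt3}{2\pi}(3d)^{-1/3}$.
\end{thm}

For $\beta=2$ and $\omega=0$, $\rho^*$ is an explicit biorthogonal ensemble. The conformal map below is in the spirit of those used for such ensembles in \cite{CW}.

\begin{proof}
\textbf{Step 1.} The measure $\varrho$. Consider $z(g)=1/g+\arctan g$ on the quadrant $\{\Re g>0>\Im g\}$. Since $z'(g)=-g^{-2}(1+g^2)^{-1}$, this is a Schwarz--Christoffel map in the variable $g^2$. It sends the three boundary arcs $(0,\infty)$, $(-\ii\infty,-\ii)$ and $(-\ii,0)$ bijectively onto $(\pi/2,\infty)$, $\pi/2-\ii(0,\infty)$ and $\ii\R$ respectively. By reflection, it maps the lower half-plane slit along $(-\ii\infty,-\ii]$ conformally onto
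$$\{\Im z>0\}\cup\{|\Re z|<\pi/2\}.$$

Let $G$ be the inverse map. In the upper half-plane, $\Im G<0$ and $G(z)\sim1/z$ at infinity. Also, $G$ is real on $\R\setminus\overline I$, and $z=\pm\pi/2+\frac13G^{-3}+O(G^{-5})$ near $\pm\pi/2$. So $G$ is the Cauchy transform of a probability measure $\varrho$ on $I$, with density $-\Im G/\pi$. This density has the stated properties.

The sine function maps the lower half-strip onto the lower half-plane. Define $\widetilde G$ there by $\widetilde G(\sin z)=-G(z)/\cos z$. On the vertical sides, $G$ and $\cos z$ are purely imaginary, so $\widetilde G$ is real outside $[-1,1]$. At infinity $G\to-\ii$ and $\tan z\to-\ii$, so $\widetilde G(w)\sim1/w$. Near $\pm1$, $\widetilde G=O(|w\mp1|^{-2/3})$. By Cauchy's formula, $\widetilde G$ is the Cauchy transform of the image of $\varrho$ under the sine.

By construction, $\Re G(x)+\cos x\,\Re\widetilde G(\sin x)=0$ on $I$. Set
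$$\mathsf w(x,y)=-\log|x-y|-\log|\sin x-\sin y|.$$
Integrating the previous identity, we find a constant $\mathsf w_*$ such that
\begin{equation}\label{eq.EL}
\int\mathsf w(x,y)\,\varrho(dy)=\mathsf w_*\qquad\text{for all }x\in\overline I.
\end{equation}

\noindent
\textbf{Step 2.} Comparison with Jacobi processes. For $\theta\in[1/2,1]$ and $\alpha\ge1$, define
$$\mathsf k(x)=\gamma\sum_{i<j}\log\frac{\sin x_j-\sin x_i}{x_j-x_i},\qquad u(x)=\mathsf k(\theta x)+\alpha\sum_i\log\cos(\theta x_i)+\frac\omega2|x|^2 .$$
The function $u$ is smooth on $(\theta^{-1}I)^N$, including at collisions. Let $\mathscr L$ be the generator of \eqref{eq.L}, and put $\Lambda=-e^{-u}\mathscr Le^u$.

The function $\psi=\prod_i\cos^\alpha x_i\prod_{i<j}(\sin x_j-\sin x_i)^\gamma$ satisfies the classical Sutherland identity
$$\frac{\Delta\psi}{2\psi}=\sum_i\frac{\alpha(\alpha-1)}{2\cos^2x_i}+\frac{\gamma(\gamma-1)}4\sum_{i<j}\Big(\frac1{\sin^2\frac{x_i-x_j}2}+\frac1{\cos^2\frac{x_i+x_j}2}\Big)-E_\alpha,$$
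where $E_\alpha=\frac12\sum_{l=0}^{N-1}(\alpha+\gamma l)^2$. For $\psi_0=\mathsf D^\gamma e^{-\omega|x|^2/2}$, the same quotient equals $\gamma(\gamma-1)\sum_{i<j}(x_i-x_j)^{-2}+O(N^2)$. Now $e^u\psi_0$ is proportional to $\psi(\theta\,\cdot)$, and $t^{-2}-\frac14\sin^{-2}(t/2)$ is bounded on $[-\pi,\pi]$. Hence, uniformly on $I^N$,
$$\Lambda=\theta^2\Big(E_\alpha-\sum_i\frac{\alpha(\alpha-1)}{2\cos^2(\theta x_i)}-\frac{\gamma(\gamma-1)}4\sum_{i<j}\frac1{\cos^2\frac{\theta(x_i+x_j)}2}\Big)+O(N^2).$$

Put $\theta_N=1-N^{-1/3}$. We use two choices of parameters:
$$(+):\ (\theta,\alpha)=(\theta_N,1),\qquad\qquad(-):\ (\theta,\alpha)=(1,C_0\sqrt N).$$
By convexity of $\cos^{-2}$, the one-body sum dominates the two-body sum in the case $(-)$ if $C_0$ is large. Therefore, on $I^N$,
\begin{equation}\label{eq.Lam}
\Lambda_+\ge\frac{\gamma^2}6N^3-CN^{8/3},\qquad\Lambda_-\le\frac{\gamma^2}6N^3+CN^{5/2}.
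\end{equation}

Let $Z$ be the diffusion obtained by adding the drift $\nabla u$ to \eqref{eq.L}. Its generator, applied to $-\sum_i\log\cos(\theta x_i)$, gives a constant minus $\theta^2(\alpha-\frac12)\sum_i\cos^{-2}(\theta x_i)$. So $Z$ never leaves $(\theta^{-1}I)^N$. It is reversible for the probability measure $\hat m=e^{2u}m/\mathcal Z$ on this set. Girsanov's theorem gives, for $f\ge0$,
\begin{equation}\label{eq.FK}
P^{\mathscr U}_t(e^uf)(x)=e^{u(x)}\,\E_x\Big[e^{-\int_0^t\Lambda(Z_s)ds}f(Z_t)\,\mathbf 1_{Z_{[0,t]}\subset\mathscr U}\Big].
\end{equation}
In the case $(-)$ the indicator equals one. Take $f=1$ and integrate against $\varphi\,m$. This gives $\inf\Lambda_+\le\lambda\le\sup\Lambda_-$, and \eqref{eq.Lam} proves the estimate on $\lambda$.

\medskip\noindent
\textbf{Step 3.} Pointwise bounds on $\varphi$. The drift of $Z$ is the gradient of $\log\psi(\theta\,\cdot)$. Since $\sin x-\sin y=2\sin\frac{x-y}2\cos\frac{x+y}2$, the Hessian of this function is at most $-\kappa$, with $\kappa=\theta^2\gamma(N-1)/2$. Wang's Harnack inequality \cite{Wa} then states that
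$$\big(\E_x[f(Z_t)]\big)^2\le\E_y[f^2(Z_t)]\,\exp\Big(\frac{2\kappa|x-y|^2}{e^{2\kappa t}-1}\Big).$$
Its proof by coupling and change of measure \cite{ATW} uses only the monotonicity of the drift, so it applies in the presence of collisions (see also \cite{RWZ}).

Take $t=C_1N^{-1}\log N$ with $C_1$ large, so that the exponential is at most $3/2$. Integrating in $y$ shows that the transition density $q_t$ of $Z$ with respect to $\hat m$ satisfies $\|q_t(x,\cdot)-1\|^2_{L^2(\hat m)}\le1/2$. By reversibility, $|q_{2t}-1|\le1/2$.

Write $\mathcal R$ for any bound of the form $CN^{5/3}\log N$. We insert \eqref{eq.Lam} and \eqref{eq.FK} in $\varphi=e^{2\lambda t}P^{\mathscr U}_{2t}\varphi$. This gives, on $\mathscr U$,
$$e^{-\mathcal R}\,\frac{m(\varphi e^{u_-})}{\mathcal Z_-}\,e^{u_-}\le\varphi\le e^{\mathcal R}\,\frac{m(\varphi e^{u_+})}{\mathcal Z_+}\,e^{u_+}.$$
We compare the two constants. A dilation shows that $\mathcal Z_-\le\mathcal Z_+$. The functions $\varphi$ and $e^{\mathsf k}$ are even and log-concave on $I^N$, so they do not decrease when $x$ is replaced by $\theta_Nx$. Moreover $\cos(\theta_Nx_i)\ge N^{-1/3}$ on $I$. Restricting the integral to $\theta_N\mathscr U$ and changing variables, we get $m(\varphi e^{u_-})\ge e^{-\mathcal R}m(\varphi e^{u_+})$. Hence a multiple $\tilde\varphi$ of $\varphi$ satisfies
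$$e^{u_--\mathcal R}\le\tilde\varphi\le e^{u_++\mathcal R}.$$
The same change of variables gives $m(\tilde\varphi)\ge e^{-\mathcal R}\int_{\mathscr U}e^{\mathsf k}\mathsf D^\beta dx$. Finally, $e^{\mathsf k}\mathsf D^\beta=\exp(-\gamma\sum_{i<j}\mathsf w(x_i,x_j))$. So, under $\rho^*$, the density of $y=\theta_Nx$ is at most
\begin{equation}\label{eq.dom}
e^{\mathcal R}\ \frac{\exp\big(-\gamma\sum_{i<j}\mathsf w(y_i,y_j)\big)}{\int_{\mathscr U}\exp\big(-\gamma\sum_{i<j}\mathsf w(x_i,x_j)\big)dx}.
\end{equation}

\noindent
\textbf{Step 4.} Concentration. By Jensen's inequality with respect to $\varrho^{\otimes N}$ and \eqref{eq.EL}, the denominator in \eqref{eq.dom} is at least $\exp(-\frac\gamma2N^2\mathsf w_*-CN\log N)$.

For the numerator, let $\epsilon=N^{-4}$. Define $\mathsf w_\epsilon\le\mathsf w$ by replacing $-\log|t|$, in both terms of $\mathsf w$, with
$$-\tfrac12\log(t^2+\epsilon^2)=\int_0^\infty\big(e^{-\epsilon s}\cos(ts)-e^{-s}\big)\frac{ds}s.$$
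Both terms of $\mathsf w_\epsilon$ are positive definite on signed measures of total mass zero. The densities of $\varrho$ and of its image under the sine belong to $L^{4/3}$. By H\"older's inequality and \eqref{eq.EL}, $\int\mathsf w_\epsilon(x,y)\varrho(dy)=\mathsf w_*+O(\epsilon^{1/4})$, uniformly on $\overline I$.

Let $\mu=\frac1N\sum_i\delta_{y_i}$, and denote Fourier transforms by hats. Expanding $\iint\mathsf w_\epsilon\,d\mu\,d\mu$ around $\varrho$ and removing the diagonal terms, we get
$$2\sum_{i<j}\mathsf w(y_i,y_j)\ge N^2\mathsf w_*+N^2\int_0^\infty|\hat\mu(s)-\hat\varrho(s)|^2e^{-s}\frac{ds}s-CN\log N .$$
The last integral is a lower semicontinuous function of $\mu$ which vanishes only at $\varrho$. By compactness, it is bounded below by a positive constant outside any neighborhood of $\varrho$. Since $\mathcal R=o(N^2)$ and $\theta_N\to1$, the bound \eqref{eq.dom} completes the proof.
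\end{proof}

\end{document}
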